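\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection} \nc{\sssec}{\subsubsection} \nc{\on}{\operatorname}
\nc{\BA}{\mathbb A} \nc{\BC}{\mathbb C} \nc{\BG}{\mathbb G} \nc{\BP}{\mathbb P}
\nc{\BZ}{\mathbb Z} \nc{\BD}{\mathbb D} \nc{\BR}{\mathbb R}
\nc{\CF}{\mathcal F} \nc{\CG}{\mathcal G} \nc{\CH}{\mathcal H} \nc{\CM}{\mathcal M}
\nc{\CO}{\mathcal O} \nc{\CR}{\mathcal R} \nc{\CV}{\mathcal V} \nc{\CY}{\mathcal Y}
\nc{\bC}{\mathbf C} \nc{\bD}{\mathbf D} \nc{\sE}{\mathsf E} \nc{\sT}{\mathsf T}
\nc{\sF}{\mathsf F} \nc{\wt}{\widetilde}
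\nc{\Sing}{\on{Sing}} \nc{\Coh}{\on{Coh}} \nc{\IndCoh}{\on{IndCoh}}
\nc{\QCoh}{\on{QCoh}} \nc{\Perf}{\on{Perf}} \nc{\DT}{\on{DT}} \nc{\MF}{\on{MF}}
\nc{\HP}{\on{HP}} \nc{\Hom}{\on{Hom}} \nc{\RHom}{\on{RHom}} \nc{\Ext}{\on{Ext}}
\nc{\Spec}{\on{Spec}} \nc{\Sym}{\on{Sym}} \nc{\Cone}{\on{Cone}}
\nc{\vdim}{\on{vdim}} \nc{\RG}{\mathrm R\Gamma} \nc{\cl}{\mathrm{cl}}

\begin{document}

\title[Donaldson--Thomas categories and vanishing cycles]{Donaldson--Thomas categories and \\ the cohomology of vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Toda's conjecture that the periodic cyclic homology of the Donaldson--Thomas category of a local surface is the $\BZ/2$-graded cohomological Donaldson--Thomas invariant. The same theorem computes the periodic cyclic homology of coherent sheaves with prescribed singular support on any quasi-smooth algebraic space. The proof cuts the category into categories of matrix factorizations, and compares the two sides on a homologically contractible tower of affine charts.
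\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

The Donaldson--Thomas invariant of a moduli space of stable sheaves on a local surface has two refinements. One is a graded vector space, the cohomology of a perverse sheaf of vanishing cycles. The other is a DG category, which Toda defined by means of singular support. Toda conjectured that the first is the periodic cyclic homology of the second. We prove this conjecture.

The argument uses nothing about surfaces. We therefore work with an arbitrary quasi-smooth stack with affine stabilizers.

\ssec{The goal: Toda's conjecture}

\sssec{}

Let $X$ be such a stack, of finite type over $\BC$. Let $\Sing(X)$ be the classical truncation of $T^*[-1]X$. The group $\BG_m$ acts on it by dilations.

A coherent complex on $X$ has a \emph{singular support}, which is a conical closed subset of $\Sing(X)$, see \cite{AG1}. Let $U\subset\Sing(X)$ be a conical open substack with complement $N$. Its \emph{DT category} is the quotient
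$$\DT_U(X):=\Coh(X)/\Coh_N(X)$$
by the complexes with singular support in $N$, see \cite{To}.

The stack $T^*[-1]X$ is also $(-1)$-shifted symplectic and canonically oriented. Hence $\Sing(X)$ carries the perverse sheaf of vanishing cycles $\varphi_X$ of \cite{BBDJS,BBBJ}. We take it with complex coefficients.

\begin{conj}[Toda, {\cite[Sects.~1.2.2 and 3]{To}}] \label{c:Toda}
If $U$ is a scheme, then
$$\HP_i(\DT_U(X))\simeq \bigoplus_{j\in\BZ} H^{i+\vdim X+2j}(U,\varphi_X),\qquad i\in\BZ/2.$$
\end{conj}

In Toda's examples, $X$ is a quasi-compact stack of sheaves (rigidified) or of pairs on a smooth projective surface. The scheme $U$ is a moduli space of stable sheaves, of ideal sheaves or of stable pairs on the total space of the canonical bundle. A stable sheaf may have unstable direct image on the surface. So $X$ has stabilizers, which need not be reductive, even though $U$ has none.

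\sssec{}

The following cases were known. For a smooth variety with a function, Efimov \cite{Ef} identified the periodic cyclic homology of matrix factorizations with vanishing cohomology; an $\ell$-adic counterpart is in \cite{BRTV}. When $X$ is an algebraic space, the periodic cyclic homology of $\Perf(X)$ is its cohomology (Feigin--Tsygan \cite{FT}), and that of $\Coh(X)$ is its Borel--Moore homology (Preygel \cite{Pr}).

Schefers \cite{Sc2} treated all singular support conditions when $X$ is the zero fiber of a map from a smooth scheme to a vector space. Toda \cite{To} proved that the two sides of Conjecture~\ref{c:Toda} have the same Euler characteristic under an additional hypothesis on $X$, which holds when $X^\cl$ is a quasi-projective scheme.

\sssec{}

For a conical locally closed subset $\Lambda=N-N'$, with $N'\subset N$ conical and closed, put $\DT_\Lambda(X):=\Coh_N(X)/\Coh_{N'}(X)$. Our result is:

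\begin{thm} \label{t:main}
Let $X$ be a quasi-smooth stack of finite type over $\BC$ with affine stabilizers. Let $U\subset\Sing(X)$ be a conical open substack which is an algebraic space. Then for all conical locally closed $\Lambda\subset U$ there are isomorphisms
$$\HP_i(\DT_\Lambda(X))\simeq \bigoplus_{j\in\BZ} H_\Lambda^{i+\vdim X+2j}(U,\varphi_X),\qquad i\in\BZ/2,$$
compatible with the long exact sequences attached to conical closed subsets of $\Lambda$. In particular, Conjecture~\ref{c:Toda} holds.
\end{thm}

The pointwise Euler characteristic of $\varphi_X$ is the function $\nu$ of Behrend \cite{Be}. We obtain:

\begin{cor}
The Euler characteristic of $\HP_*(\DT_U(X))$ is $(-1)^{\vdim X}\int_U\nu\,d\chi$. Thus, for every local surface, the DT, MNOP and PT categories of \cite{To} recover the corresponding numerical invariants.
\end{cor}

If $X$ is itself an algebraic space, we can take $U=\Sing(X)$. This removes the global complete intersection hypothesis from the computation of Schefers:

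\begin{cor}
Let $X$ be a quasi-smooth algebraic space of finite type, and let $N\subset\Sing(X)$ be conical and closed. Then $\HP_*(\Coh_N(X))$ is the $2$-periodization of $H_N^{*+\vdim X}(\Sing(X),\varphi_X)$, the microlocal homology of Nadler and Schefers \cite{Sc1}.
\end{cor}

In Sect.~\ref{ss:complements} we show that the categories in Theorem~\ref{t:main} have Blanc's lattice property. We also show there that the theorem is unchanged if $\HP$ is formed from the $\BZ/2$-graded Hochschild complex, as a vector space over $\BC(\!(u)\!)$.

\begin{rem}
Some hypothesis on $U$ is needed: the formula fails for $U=X=BG$ with $G$ a non-trivial finite group. Our isomorphisms are built from a choice of charts, and we do not claim that they are independent of it.
\end{rem}

\ssec{The methods: slices and towers}

\sssec{}

The passage from a global complete intersection to a general $X$ meets two obstacles. First, $2$-periodic complexes of sheaves have negative Ext groups, so local isomorphisms do not glue as they do for perverse sheaves. Second, $\HP$ does not satisfy smooth descent, so an atlas of $X$ does not obviously compute it.

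\sssec{}

We deal with the second obstacle by localizing on $\Sing(X)$ rather than on $X$. The category of singularities is local over the projectivization $\BP\Sing(X)$, see \cite{Ste,AG2}; we need only the Zariski form of this fact. We show that along a small stratum without automorphisms it is a category of matrix factorizations on a \emph{slice}. A slice is a subvariety of a Landau--Ginzburg model of a chart, transversal to the fibers of the chart.

\sssec{}

We deal with the first obstacle by not gluing at all. We construct a tower of affine schemes $Y_1\to Y_2\to\cdots$, smooth over $X$, whose fibers become homologically contractible in the limit. It plays the role of Jouanolou's device and of Totaro's approximations to $BG$ \cite{Tot}. As in \cite[Sect.~6]{AG2}, a statement about the fibers is turned into one about sheaves through the map $f_!f^!\to\on{Id}$.

The cohomology of $\varphi_X$ is then the image of a single restriction map from $Y_m$ to $Y_n$. Slices allow us to deduce the same for $\HP$. It remains to compare the two theories on global complete intersections, \emph{functorially under pullback}.

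\ssec{Contents}

Part I is local. In Sect.~\ref{s:supp} we prove the auxiliary generation statement that lets us compute morphisms in $\DT_\Lambda(X)$ on charts. Sect.~\ref{s:MF} contains the functorial comparison for matrix factorizations, and Sect.~\ref{s:slices} the slice theorem.

Part II is global. We construct the tower in Sect.~\ref{s:tower} and prove Theorem~\ref{t:main} in Sect.~\ref{s:proof}.

\ssec{Conventions}

\sssec{}

A \emph{stack} is a derived Artin $1$-stack of finite type over $\BC$ with affine stabilizers. As in \cite{LM}, diagonals are separated and quasi-compact. A \emph{chart} of $X$ is a smooth morphism $Y\to X$ with $Y$ affine. We often denote a subset of $\Sing(X)$ and its preimages by the same letter.

\sssec{}

Small DG categories are replaced by their idempotent completions, which does not affect $\HP$. A \emph{localizing invariant} takes exact sequences of such categories to exact triangles.

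Constructible sheaves are taken in the analytic topology. For $\Lambda$ locally closed, $H^*_\Lambda$ is cohomology with supports, computed in any open set in which $\Lambda$ is closed.

\bigskip

\centerline{\bf Part I: Local theory.}

\section{Categories with prescribed singular support} \label{s:supp}

In this section we identify $\DT_\Lambda(X)$ with the compact objects of a category that satisfies smooth descent.

\ssec{Recollections: singular support}

Let $X$ be a quasi-smooth stack. The category $\IndCoh(X)$ is compactly generated, and its compact objects form $\Coh(X)$, see \cite{DG}. We use the following facts from \cite[Sects.~3, 4, 7, 8]{AG1}, which builds on \cite{BIK}.

\smallskip

\noindent(S1) We have $\Sing(X)=\Spec_{X^\cl}\Sym\CH^1(T_X)$, and its formation commutes with smooth base change. For $X$ affine, a function of weight $j$ on $\Sing(X)$ acts on all objects by an operator of degree $2j$. These operators come from the action of $T_X[-1]$ by the Atiyah class, so they commute with smooth pullback. For coherent $F$ and $G$, the module $\Ext^*(F,G)$ is finitely generated and supported on the intersection of the singular supports.

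\smallskip

\noindent(S2) For conical closed $N$ there is a triangle of continuous functors $\Gamma_N\to\on{Id}\to L_N$, where $\Gamma_N$ is the colocalization onto $\IndCoh_N(X)$. It commutes with smooth pullback. We have $\Gamma_N\Gamma_M=\Gamma_{N\cap M}$ and $L_NL_M=L_{N\cup M}$. If $X$ is affine and $N=\{h=0\}$, then $L_N$ inverts $h$.

\smallskip

\noindent(S3) Let $g:X'\to X$ be a map of quasi-smooth stacks whose codifferential $X'\times_X\Sing(X)\to\Sing(X')$ is an isomorphism on classical truncations. Then $g^!$ preserves the condition of having singular support in $N$. If $g$ is schematic, so does $g_*$. Serre duality $\BD$ preserves singular support.

\ssec{Statement of the result}

For global complete intersections in smooth stacks, the next statement is proved in \cite[Sect.~9.2]{AG1}. We need it for all $X$, and we reduce to that case.

\begin{prop} \label{p:gen}
The category $\IndCoh_N(X)$ is generated by $\Coh_N(X)$.
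\end{prop}

\sssec{} \label{sss:DT}

By Proposition~\ref{p:gen} and \cite{Ne}, $\DT_\Lambda(X)$ is the category of compact objects in $\IndCoh_N(X)/\IndCoh_{N'}(X)$. By (S2) it depends only on $\Lambda$, and its morphism complexes are $\RHom(F,L_{N'}G)$. A conical closed subset $\Lambda'\subset\Lambda$ gives an exact sequence
$$\DT_{\Lambda'}(X)\to\DT_\Lambda(X)\to\DT_{\Lambda-\Lambda'}(X).$$
These sequences are functorial for pullback to a chart. They are also functorial for pullback along any $X$-morphism of charts, since such a morphism is quasi-smooth and satisfies (S3).

\begin{cor} \label{c:pullbacks}
For a chart $f:Y\to X$, the objects $f^*F$ with $F\in\Coh_N(X)$ generate $\Coh_N(Y)$ as a thick subcategory.
\end{cor}

\begin{proof}
Stratify $X$ by smooth stacks $Z$ with affine diagonal. The category $\IndCoh(Y)$ is generated by direct images from the smooth schemes $Y\times_XZ$. Each of these is quasi-affine over $Z$, so its derived category is generated by pullbacks from $Z$. By base change, $f^*\IndCoh(X)$ generates $\IndCoh(Y)$. Now apply $\Gamma_N$ and Proposition~\ref{p:gen}.
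\end{proof}

\ssec{Proof of Proposition~\ref{p:gen}, Step 1}

\sssec{}

We argue by Noetherian induction on a closed subset $Z\subset X$, the claim being that the proposition holds for all $N$ lying over $Z$.

Choose a non-empty open $Z^\circ\subset Z$ which, with its reduced structure, is a gerbe over a smooth connected affine scheme and has affine diagonal. We may assume that $\CV:=\CH^1(T_X)|_{Z^\circ}$ is a vector bundle. We will shrink $Z^\circ$ finitely many times. Put $X^\circ:=X-(Z-Z^\circ)$.

Call a map $Z'\to Z^\circ$ \emph{admissible} if it is a composition of gerbes with smooth unipotent fibers and of a finite \'etale surjection, and if $Z'=BG$ for a smooth affine group scheme $G$ over a smooth connected affine scheme. Admissible maps exist after shrinking, since the generic gerbe is neutral over a finite extension. Direct image along an admissible map preserves $\Coh$.

\begin{lem} \label{l:kill}
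Let $Z'\to Z^\circ$ be admissible, let $\CF\in\Coh(Z')^{\leq0}$, and let $p\geq2$. After shrinking $Z^\circ$, any given class in $H^p(Z',\CF)$ vanishes on some $Z''\to Z'$ which is admissible over $Z^\circ$.
\end{lem}

\begin{proof}
By spreading out, we may work with a group $G$ over a field of characteristic $0$. Write $G=L\ltimes\exp(\mathfrak u)$ with $L$ reductive. Let $\mathfrak f_c$ be the free nilpotent Lie algebra of class $c$ on the $L$-module $\mathfrak u$. For large $c$, the group $G_c:=L\ltimes\exp(\mathfrak f_c)$ surjects onto $G$ with unipotent kernel.

It suffices to show that $\on{colim}_c H^p(G_c,M)=0$ for $p\geq2$ and every finite-dimensional $G$-module $M$. We have $H^p(G_c,M)=H^p(\mathfrak f_c,M)^L$, and $M$ is an iterated extension of trivial $\mathfrak u$-modules. So we only need $\on{colim}_c H^p(\mathfrak f_c)=0$. This cohomology is graded by word length. In lengths at most $c$ it agrees with that of the free Lie algebra, which vanishes for $p\geq2$.
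\end{proof}

\sssec{}

For admissible $Z'$, let $g_0:Z'\to X^\circ$ be the natural map. Let $\wt Z:=\Spec_{Z'}\Sym(\CV^\vee[1])$ be the derived zero locus of the zero section of $\CV$.

\begin{lem}
For a suitable $Z'$, the map $g_0$ extends to a map $g:\wt Z\to X^\circ$ satisfying the condition in \emph{(S3)}.
\end{lem}

\begin{proof}
Let $\wt Z_n$ be the $n$-th Postnikov truncation of $\wt Z$. It is a square-zero extension of $\wt Z_{n-1}$ by $\Lambda^n\CV^\vee[n]$, and it equals $\wt Z$ for large $n$.

Extensions of $g_0$ to $\wt Z_1$ are classified by $H^1(Z',g_0^*T_X\otimes\CV^\vee)$. We want one that induces the identity map $\CV\to\CH^1(g_0^*T_X)$; this guarantees the condition on the codifferential. The obstruction lies in $H^2(Z',\tau^{\leq0}(g_0^*T_X)\otimes\CV^\vee)$.

For $n\geq2$, the obstruction to extending from $\wt Z_{n-1}$ to $\wt Z_n$ lies in $H^n(Z',g_0^*T_X[1]\otimes\Lambda^n\CV^\vee)$. The complex $g_0^*T_X[1]$ lives in degrees $\leq0$. Hence Lemma~\ref{l:kill} removes these obstructions one at a time.
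\end{proof}

\ssec{Proof of Proposition~\ref{p:gen}, Step 2}

We now prove the proposition for $X^\circ$.

\sssec{}

We claim that $g_*$ sends $\Coh_N(\wt Z)$ to $\Coh_N(X^\circ)$. Coherence follows from admissibility.

For the support, consider the standard affine atlas of $Z'=BG$, and let $a:T\to\wt Z$ be its base change. The stack $Z'$ is smooth and has finite cohomological dimension \cite{DG}, so $\CO_{Z'}$ has finite injective dimension. It is therefore a direct summand of a finite stupid truncation of its \v Cech resolution.

Tensoring with $E\in\Coh_N(\wt Z)$, we see that $E$ lies in the thick subcategory generated by $a_*\IndCoh_N(T)$. The map $g\circ a$ is affine, because this can be checked on reduced stacks and $Z^\circ$ has affine diagonal. The claim now follows from (S3).

\sssec{}

Let $0\neq K\in\IndCoh_N(X^\circ)$. As $K$ is supported on $Z^\circ$ and $Z'\to Z^\circ$ is a smooth surjection, $g_0^!K\neq0$. So $g^!K$ is a non-zero object of $\IndCoh_N(\wt Z)$.

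By \cite[Sect.~9.2]{AG1}, there is $E\in\Coh_N(\wt Z)$ with $\RHom(E,g^!K)\neq0$. The functors $g_*$ and $g^!$ are dual under Serre duality \cite[Sect.~4.4]{DG}, so
$$\RHom(\BD g_*\BD E,K)\simeq\RHom(E,g^!K)\neq0.$$
Since $\BD g_*\BD E\in\Coh_N(X^\circ)$, this completes Step 2.

\ssec{Proof of Proposition~\ref{p:gen}, Step 3}

\sssec{}

Let $M$ be the preimage of $Z-Z^\circ$ in $\Sing(X)$. By induction, the proposition holds for $M$ and for $M\cap N$. We use the localization theorem of Thomason and Neeman \cite{Ne} to show that every $F^\circ\in\Coh_N(X^\circ)$ is a summand of the restriction of an object of $\Coh_N(X)$.

The object $F^\circ\oplus F^\circ[1]$ extends to some $F\in\Coh(X)$, which lies in $\Coh_{M\cup N}(X)$. Its image in
$$\IndCoh_{M\cup N}(X)/\IndCoh_N(X)\simeq\IndCoh_M(X)/\IndCoh_{M\cap N}(X)$$
is compact. Hence, for $F':=F\oplus F[1]$, there is $G\in\Coh_M(X)$ with $L_NG\simeq L_NF'$.

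The map $L_{M\cap N}F'\to L_NF'$ becomes invertible after applying $\Gamma_M$. So $G\to L_NF'$ lifts to a map $G\to L_{M\cap N}F'$. The latter is represented by a roof $G\leftarrow G'\to F'$ whose left arrow has cone in $\Coh_{M\cap N}(X)$. Then $\Cone(G'\to F')$ is coherent, is killed by $L_N$, and agrees with $F'$ on $X^\circ$.

\sssec{}

Let $K\in\IndCoh_N(X)$ be right orthogonal to $\Coh_N(X)$. Then $\Gamma_MK=\Gamma_{M\cap N}K=0$, so $K$ is the direct image of its restriction to $X^\circ$. By the above, this restriction is right orthogonal to $\Coh_N(X^\circ)$. It vanishes by Step 2. \qed

\section{Matrix factorizations and vanishing cycles} \label{s:MF}

The goal of this section is a graded form of Efimov's theorem that is functorial under all pullbacks.

\ssec{Recollections: matrix factorizations}

\sssec{}

A \emph{model} is a smooth quasi-projective scheme $V$ with an action of $\BG_m$ and a function $W$ of weight $1$. A map of models is an equivariant map that respects the functions. Put
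$$\phi_W:=\bigl(\RG_{\{\on{Re}W\leq0\}}\BC_V\bigr)|_{W^{-1}(0)}.$$
This complex is supported on the critical locus of $W$. A map of models $g:(V',W')\to(V,W)$ induces a map $g^*\phi_W\to\phi_{W'}$.

Let $\MF(V)$ be the DG category of graded matrix factorizations of $W$, in which functions of weight $j$ have degree $2j$. For an invariant locally closed $\Lambda\subset V$, define $\MF_\Lambda(V)$ by means of supports, as for $\DT_\Lambda$. For $\Lambda$ open, this is $\MF(\Lambda)$.

\sssec{}

We use two standard facts, see \cite{Is}, \cite[Appendix~H]{AG1} and \cite[Sect.~2]{To}.

\smallskip

\noindent(M1) \emph{Koszul duality.} Let $Y$ be the derived zero locus of a section $s$ of a vector bundle $E$ on a smooth quasi-projective scheme $A$. Let $V$ be the total space of $E^\vee$, and let $W$ be the function defined by $s$. Then the critical locus of $W$ is $\Sing(Y)$, and $\Coh(Y)\simeq\MF(V)$. This equivalence is functorial under base change along maps $A'\to A$ of smooth schemes. It takes singular support to support. For $A$ affine and $E$ trivial, it takes the operators of (S1) to multiplication by functions on $V$.

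\smallskip

\noindent(M2) Regard $\BA^n$ as a model with zero function and coordinates $t_i$ of weight $1$. Then $\MF(\BA^n)=\Perf(\BC[t_1,\dots,t_n])$, and
$$\MF_{\Lambda\times\Lambda'}(V\times\BA^n)\simeq\MF_\Lambda(V)\otimes\MF_{\Lambda'}(\BA^n).$$

\ssec{Recollections: periodic cyclic homology}

\sssec{}

The functor $\HP$ is a localizing invariant with values in modules over $\BC[u^{\pm1}]$, where $\deg u=2$. It has the following properties.

\smallskip

\noindent(H1) Let $R$ be a DG algebra with an auxiliary non-negative grading such that $R_0=\BC$. Then $\HP(\bC)\to\HP(\bC\otimes\Perf(R))$ is an isomorphism for every $\bC$. This follows from the $\BA^1$-invariance of $\HP$ in characteristic $0$.

\smallskip

\noindent(H2) There is an isomorphism $\HP(\Perf(Z))\simeq\RG(Z,\BC)[u^{\pm1}]$ of functors from classical quasi-projective schemes to complexes; compare \cite{FT}. Indeed, both sides are cdh sheaves \cite{CHSW}, and on smooth affine schemes this is the comparison with the de Rham complex.

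\smallskip

\noindent(H3) \emph{D\'evissage.} Let $i:H\to S$ be the derived zero locus of a section of a line bundle on a smooth scheme. Then $i_*:\HP(\Coh(H))\to\HP(\Perf_H(S))$ is an isomorphism. For classical $H$ this is \cite[Theorem~A.2]{Kh2}, which rests on \cite{Pr}; see also \cite{BW}. On components where the section vanishes identically, it follows Zariski locally from (H1).

\sssec{}

Put $\bD_n:=\MF(\BA^n-0)$. Thus $\bD_1=\Perf(\BC[t^{\pm1}])$.

\begin{lem} \label{l:period}
There are exact sequences, natural in $\bC$,
$$0\to\HP_*(\bC)\to\HP_*(\bC\otimes\bD_n)\to\HP_{*-1}(\bC)\to0.$$
The restriction $\bD_2\to\bD_1$ to a coordinate line induces the identity on the left term and zero on the right term.
\end{lem}

\begin{proof}
The category $\bD_n$ is the quotient of $\Perf(\BC[t_1,\dots,t_n])$ by the subcategory generated by the module $\BC$. The endomorphism algebra of this module is an exterior algebra. By (H1), both categories have periodic cyclic homology $\HP(\bC)$ after tensoring with $\bC$.

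The map between these two copies of $\HP(\bC)$ is zero by additivity, applied to the Koszul resolution of $\BC$. Finally, restriction to a line sends $\BC$ to $\BC\oplus\BC[-1]$, which again induces zero.
\end{proof}

\ssec{Statement of the result}

\begin{thm} \label{t:local}
For every model $(V,W)$ and every invariant locally closed $\Lambda\subset V$ there is an isomorphism
$$\HP_i(\MF_\Lambda(V))\simeq\bigoplus_jH^{i+2j}_\Lambda(V,\phi_W).$$
These isomorphisms commute with pullback along maps of models, and with the long exact sequences in $\Lambda$.
\end{thm}

\sssec{}

Call a model \emph{free} if $V$ is the complement of the zero section in a line bundle $L^{-1}$ over a smooth quasi-projective scheme $S$. Then $W$ is a section $w$ of $L$. In Steps 1 and 2 we construct an isomorphism
\begin{equation} \label{e:free}
\HP(\MF(V))\simeq\RG(V,\phi_W)[u^{\pm1}]
\end{equation}
of functors from free models to complexes. The idea is to express the left-hand side using only \emph{pullbacks} of perfect complexes, to which (H2) applies.

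\ssec{Proof of Theorem~\ref{t:local}, Step 1}

\sssec{}

Let $i:H\to S$ be the derived zero locus of $w$. By (M1) we have $\MF(V)\simeq\Coh(H)/\Perf(H)$. Hence, by (H3),
\begin{equation} \label{e:cone}
\HP(\MF(V))\simeq\Cone\bigl(i_*:\HP(\Perf(H))\to\HP(\Perf_H(S))\bigr).
\end{equation}

Consider the scheme
$$B:=\{(x,y)\in L\times\BA^1\mid xy=w\},$$
which is flat over $S$. Its open subscheme $\{x\neq0\}$ is $V$, and $y|_V=W$. The derived zero locus of $x$ is $D:=H\times\BA^1$. Let $\sigma:S\to B$ be the section $y=1$.

Pullback to $D$ followed by direct image defines a functor $\theta:\Perf(H)\to\Perf_D(B)$. By base change, $\sigma^*\circ\theta\simeq i_*$. All these data are pulled back from the universal case $S=\BA^1/\BG_m$, so they are functorial in the model.

\begin{lem}
The functor $\theta$ induces an isomorphism on $\HP$.
\end{lem}

\begin{proof}
By Zariski descent we may assume that $L$ is trivial. Let
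$$p:\bar B:=\{xy_0=wy_1\}\subset S\times\BA^1\times\BP^1\longrightarrow S\times\BA^1$$
be the derived blow-up along $H\times0$. Its exceptional divisor is $\bar D=H\times\BP^1$, and $B=\{y_1\neq0\}$. The blow-up formula \cite{Kh1} says that $\Perf(\bar B)$ has a semiorthogonal decomposition with two pieces. They are $p^*\Perf(S\times\BA^1)$ and the direct image of $\Perf(H)\boxtimes\CO(-1)$ from $\bar D$. We obtain an exact sequence
$$\Perf(H)\to\Perf_{\bar D}(\bar B)\overset{p_*}\longrightarrow\Perf_{H\times0}(S\times\BA^1).$$
We also have the exact sequence
$$\Perf_{H\times\infty}(\bar B)\to\Perf_{\bar D}(\bar B)\to\Perf_D(B).$$
The resulting functor $\Perf(H)\to\Perf_D(B)$ is $\theta$. So it suffices to show that the other composite,
$$p_*:\Perf_{H\times\infty}(\bar B)\to\Perf_{H\times0}(S\times\BA^1),$$
induces an isomorphism on $\HP$.

The open set $\{y_0\neq0\}$ is $S\times\BA^1$, with coordinate $y_1/y_0$. Thus both categories are $\Perf_H(S)\otimes\Perf_0(\BA^1)$. By (H1), direct image from $\Perf_H(S)$ along the zero section induces an isomorphism on $\HP$ for each of them. The map $p$ identifies the two zero sections, and the lemma follows.
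\end{proof}

\sssec{}

We can therefore replace $i_*$ in \eqref{e:cone} by $\sigma^*:\HP(\Perf_D(B))\to\HP(\Perf_H(S))$. Apply (H2) to the square of schemes formed by $B$, $V$, $\sigma(S)$ and $\sigma(S-H)$, and take the two cones in the opposite order. We obtain a functorial isomorphism
\begin{equation} \label{e:pairs}
\HP(\MF(V))\simeq\Cone\bigl(\RG(B,\sigma(S);\BC)\to\RG(V,\sigma(S-H);\BC)\bigr)[u^{\pm1}],
\end{equation}
where the terms on the right are relative cohomology.

\ssec{Proof of Theorem~\ref{t:local}, Step 2}

\sssec{}

Put $\CG:=\RG_{\{\on{Re}y\leq0\}}\BC_B$. The open set $B_+:=\{\on{Re}y>0\}$ is the product of $S$ and a half-plane. Likewise, $V\cap B_+$ is the product of $S-H$ and a half-plane. So the map in \eqref{e:pairs} is the top row of the functorial square
$$
\begin{CD}
\RG(B,\CG) @>>> \RG(V,\CG)\\
@VVV @VVV\\
\RG(B_0,\CG) @>>> \RG(V\cap B_0,\CG).
\end{CD}
$$
Here $B_0:=\{y=0\}$ is the total space of $L|_H$. The bottom right corner is $\RG(V,\phi_W)$. To obtain \eqref{e:free}, it suffices to show that the square is a pushout and that its bottom left corner vanishes.

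\sssec{}

Replace $\RG$ by direct image to $S$, and consider the stalks at $s\in S$. If $s\notin H$, then near $s$ we have $B=V$ and $B_0=\emptyset$, and there is nothing to prove.

Let $s\in H$, and trivialize $L$ near $s$. The group $\BR_{>0}$ acts on $B$ by $(\lambda x,\lambda^{-1}y)$, and $\CG$ is equivariant. Since $V/\BR_{>0}\to S$ is proper, both stalks in the right column equal the cohomology of $\CG$ on the fiber $V_s$. It remains to show that both stalks in the left column vanish.

\smallskip

\emph{Top left.} Scale $|x|^2-|y|^2$ to zero, keeping $xy$ and the arguments of $x$ and $y$ fixed. This is a deformation retraction over $S$ of $B$ onto $\{|x|=|y|\}$. The latter space is proper over $S$, and its fiber over $s$ is a point. So the direct images of $\BC_B$ and of $\BC_{B_+}$ both have stalk $\BC$, and that of $\CG$ has stalk $0$.

\smallskip

\emph{Bottom left.} As $\CG|_{B_0}$ is conic, the stalk in question is the stalk of $\CG$ at the point $(s,0,0)$, see \cite[Proposition~3.7.5]{KS}. Intersect $B_+$ with the neighborhood $\{s'\in O,\ |x|<\epsilon,\ |y|<\epsilon\}$ of this point. The result is a bundle of half-annuli over the neighborhood $\{s'\in O,\ |w(s')|<\epsilon^2\}$ of $s$. In the limit its cohomology is $\BC$, so the stalk of $\CG$ is $0$.

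\ssec{Proof of Theorem~\ref{t:local}, Step 3}

Write $\Lambda=O-O'$ with $O'\subset O$ invariant and open. Both sides of the theorem are computed by the fiber of restriction from $O$ to $O'$. So \eqref{e:free} proves the theorem for free models.

For an arbitrary model, consider the map of free models
$$V\times(\BA^1-0)\to V\times(\BA^2-0),$$
with supports in the preimages of $\Lambda$. By (M2) and Lemma~\ref{l:period}, the image of the induced map on $\HP_*$ is $\HP_*(\MF_\Lambda(V))$. By the K\"unneth formula, the image of the induced map on vanishing cohomology is $H^*_\Lambda(V,\phi_W)$. Both identifications are given by pullback from $V$, so they have the required compatibilities. \qed

\section{Slices} \label{s:slices}

In this section we describe $\DT_\Lambda(X)$ by matrix factorizations when $\Lambda$ is small.

\ssec{Presentations of charts}

\sssec{} \label{sss:pres}

A \emph{presentation} of a chart $Y\to X$ identifies $Y$ with the derived zero fiber of a map $s:A\to\BA^r$, with $A$ smooth and affine. The associated model is $V=A\times\BA^r$, with $W=\sum t_js_j$.

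Put $\Phi:=\varphi_X[-\vdim X]$. We need only one property of this complex, see \cite[Sects.~2 and 4]{Ki}: \emph{for a chart with a presentation, the pullback of $\Phi$ to $\Sing(Y)$ is isomorphic to an even shift of $\phi_W$.}

Call a map of models $g:V'\to V$ \emph{transversal} if the following holds at each point of $g^{-1}(\Sing(Y))$: the tangent space of $V$ is spanned by the image of $dg$ and the image of the relative tangent space of $\Sing(Y)\to\Sing(X)$.

\begin{lem} \label{l:pres}
\emph{(a)} Every chart has a presentation.

\emph{(b)} Let $Y\to Y'$ be an $X$-morphism of charts, and let $A'\to\BA^r$ be a presentation of $Y'$. Then there is a map $A\to A'$ of smooth affine schemes such that $Y\simeq A\times_{A'}Y'$ over $Y'$ and the resulting map of models is transversal.
\end{lem}

\begin{proof}
Let $Y\to Y'$ be any quasi-smooth closed embedding, with $Y'$ closed in a smooth affine scheme $A'$. Replace $A'$ by an affine \'etale neighborhood of $Y$ on which the normal bundle extends to a vector bundle $F$, see \cite[Tag~07M5]{Sta}. Since $F^\vee$ is projective, its map to the conormal bundle lifts to the fiber of $\CO_{Y'}\to\CO_Y$. This gives a section of $F|_{Y'}$ vanishing on $Y$, which we extend to a section $z$ on $A'$.

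The closed embedding of $Y$ into the derived zero locus of $z|_{Y'}$ has zero cotangent complex, so it is also open. After inverting a function on $A'$ that equals $1$ on $Y$, it is an isomorphism.

For (a), apply this with $Y'=A'$ an affine space. Choose $F'$ such that $F\oplus F'$ is trivial. Let $A$ be the total space of $F'$, and let $s$ be the sum of $z$ and the tautological section.

For (b), first multiply $Y'$ and $A'$ by an affine space to make $Y\to Y'$ a closed embedding. Let $A$ be the zero locus of $z$. Since $Y$ is smooth over $X$, the map $dz:T_{Y'/X}\to F$ is surjective along $Y$. This gives transversality. It also shows that $A$ is smooth near $Y$, and we shrink $A$ accordingly.
\end{proof}

\begin{lem} \label{l:transv}
If $g:(V',W')\to(V,W)$ is transversal, then $g^*\phi_W\to\phi_{W'}$ is an isomorphism near $g^{-1}(\Sing(Y))$.
\end{lem}

\begin{proof}
A section $v$ of $T_{Y/X}$ is an infinitesimal automorphism of $Y$ over $X$. Represent it by a degree $0$ derivation of the Koszul algebra of $s$ that commutes with the differential. This is an infinitesimal automorphism of $A$ and of the bundle $A\times\BA^r$ that preserves $s$. It induces a vector field $\wt v$ on $V$ with $\wt v(W)=0$. By functoriality of $\Sing$, the restriction of $\wt v$ to $\Sing(Y)=Y\times_X\Sing(X)$ is $(v,0)$.

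Let $v_1,\dots,v_k$ generate $T_{Y/X}$. Near a point of $g^{-1}(\Sing(Y))\times0$, the holomorphic map
$$V'\times\BC^k\to V,\qquad(v',a)\mapsto\exp(a_1\wt v_1)\cdots\exp(a_k\wt v_k)\,g(v')$$
is defined and is a submersion. It pulls $W$ back to $W'\circ\on{pr}_1$. Vanishing cycles commute with pullback along this map and along $\on{pr}_1$. Restricting to $V'\times0$ gives the lemma.
\end{proof}

\ssec{Statement of the result}

\sssec{} \label{sss:split}

For the rest of this section, let $U\subset\Sing(X)$ be a conical open substack such that $P:=U/\BG_m$ is an algebraic space. Then $P$ is open in $\BP\Sing(X)$. We identify subsets of $P$ with conical subsets of $U$. For a chart $Y$ we write $P_Y:=Y\times_XP$; it is open in the scheme $\BP\Sing(Y)$.

We say that a reduced locally closed $\Lambda\subset P$ is \emph{split by $Y$} if there exist:
\begin{itemize}
\item an open $P^\circ\subset P$ in which $\Lambda$ is closed;
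\item an affine open $O=\{h\neq0\}\subset\BP\Sing(Y)$ contained in $P^\circ_Y$, where $h$ is homogeneous of positive weight;
\item functions $z_1,\dots,z_d$ on $O$, with zero scheme $\Sigma$, such that the $dz_j$ form a basis of $\Omega_{O/P}$ along $\Sigma$ and $\Sigma\times_P\Lambda\to\Lambda$ is an isomorphism.
\end{itemize}
In this case $\Sigma$ is an \'etale neighborhood of $\Lambda$, and $\Lambda$ is affine. Closed subsets of $\Lambda$ are split by the same data.

\begin{lem} \label{l:strata}
Suppose that every point of $P$ lifts to $P_Y$ with the same residue field. Then there are open subsets $\emptyset=P_0\subset\dots\subset P_r=P$ such that each $P_i-P_{i-1}$ is split by $Y$.
\end{lem}

\begin{proof}
By Noetherian induction, it suffices to split a dense open subset of a given irreducible locally closed $\Lambda$. After shrinking, $\Lambda$ is closed in some $P^\circ$, and the smooth map $\Lambda_Y\to\Lambda$ has a section. Near its generic point, the section is cut out in $\Lambda_Y$ by relative \'etale coordinates. Lift them to functions $z_j$ on a sufficiently small $O$.

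Then $\Sigma\times_P\Lambda$ maps isomorphically onto an open subset $\Lambda'\subset\Lambda$. Remove $\Lambda-\Lambda'$ from $P^\circ$. Its preimage in $O$ is closed and disjoint from $\Sigma$, so we can remove it as well by inverting a function that equals $1$ on $\Sigma$.
\end{proof}

\sssec{}

Let $\Lambda$ be split by $Y$, and choose \emph{any} presentation of $Y$. Lift $h$ to a homogeneous function on $V$. Let $S_0\subset A\times\BP^{r-1}$ be the affine open set where this lift is non-zero; it contains $O$ as a closed subscheme.

Lift the $z_j$ to $S_0$, and let $S$ be their zero scheme. Their differentials are independent along $S\cap O=\Sigma$. After inverting a function that equals $1$ on $O$, they are independent along $S$.

Let $\iota:V_S\to V_{S_0}$ be the preimages of $S\subset S_0$ in $V$. We call $V_S$ a \emph{slice}. The map $V_S\to V$ is transversal, and $\Lambda$ is identified with a closed subset of $S$.

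\begin{thm} \label{t:slice}
The composite functor
$$\rho:\DT_\Lambda(X)\to\DT_\Lambda(Y)\simeq\MF_\Lambda(V)\to\MF_\Lambda(V_S)$$
is an equivalence. The same holds for every locally closed subset of $\Lambda$.
\end{thm}

The second assertion follows from the first, applied to closed subsets of $\Lambda$, by passing to quotients.

\ssec{Proof of Theorem~\ref{t:slice}, Step 1}

We show that $\rho$ is fully faithful.

\sssec{}

Let $N\subset\Sing(X)$ be the closure of the cone over $\Lambda$. Let $M$ be the complement of the cone over $P^\circ$. For $F,G\in\Coh_N(X)$, the morphisms in $\DT_\Lambda(X)$ are $\RHom(F,L_MG)$, see Sect.~\ref{sss:DT}.

For a chart $Y'$, the graded module $\bigoplus_j\Ext_{Y'}^{q+2j}(F,G)$ defines a coherent sheaf on $P^\circ_{Y'}$. By (S1) and flat base change, these sheaves descend to a coherent sheaf $\CM^q$ on $P^\circ$. It is set-theoretically supported on the affine scheme $\Lambda$. Hence
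\begin{equation} \label{e:vanish}
H^p(P^\circ,\CM^q)=0\quad\text{for }p>0.
\end{equation}

\sssec{}

We claim that
\begin{equation} \label{e:Ext}
H^q\RHom(F,L_MG)\simeq\Gamma(P^\circ,\CM^q).
\end{equation}

Send an open subset of $P^\circ_{Y'}$ to $\RHom_{Y'}(F,L_{M'}G)$, where $M'$ is the complement of its cone. By (S2), this is a Zariski sheaf of complexes $\CR_{Y'}$ whose cohomology sheaves are the pullbacks of the $\CM^q$. By smooth descent,
$$\RHom(F,L_MG)\simeq\lim_{Y'}\RG(P^\circ_{Y'},\CR_{Y'})\simeq\lim_{a\to-\infty}\lim_{Y'}\RG(P^\circ_{Y'},\tau^{\geq a}\CR_{Y'}),$$
where $Y'$ runs over charts and smooth maps between them.

Again by smooth descent, $\lim_{Y'}\RG(P^\circ_{Y'},\CM^q)=\RG(P^\circ,\CM^q)$. By \eqref{e:vanish}, this complex is concentrated in degree $0$. Therefore the $a$-th term of the outer limit has cohomology $\Gamma(P^\circ,\CM^q)$ in each degree $q\geq a$. This proves \eqref{e:Ext}.

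\sssec{}

Let $C$ be the complex of morphisms between the images of $F$ and $G$ in $\MF(V_{S_0})$. By (M1), we have $H^q(C)=\Gamma(O,\CM^q)$, compatibly with the action of the $z_j$. By the projection formula, $\RHom(\rho F,\rho G)$ is the tensor product of $C$ with the Koszul complex of $z_1,\dots,z_d$.

On $O$, this Koszul complex resolves $\CO_\Sigma$, and both $O$ and $\Sigma$ are flat over $P^\circ$. So the $z_j$ have no higher Koszul homology on $\Gamma(O,\CM^q)$. It follows that
$$\Ext^q(\rho F,\rho G)\simeq\Gamma(\Sigma,\CM^q).$$
Under \eqref{e:Ext}, the functor $\rho$ acts by the restriction map $\Gamma(P^\circ,\CM^q)\to\Gamma(\Sigma,\CM^q)$. This map is bijective, since $\Sigma$ is an \'etale neighborhood of the support of $\CM^q$.

\ssec{Proof of Theorem~\ref{t:slice}, Step 2}

Let $K\in\MF_\Lambda(V_S)$. By Corollary~\ref{c:pullbacks}, the object $\iota_*K$ lies in the thick subcategory generated by pullbacks from $\Coh_N(X)$. So $\iota^*\iota_*K$ lies in the essential image of $\rho$, which is thick by Step 1. It remains to show that $K$ lies in the thick subcategory generated by $\iota^*\iota_*K$.

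To compute $\iota^*\iota_*K$, we may replace $S_0$ by an \'etale neighborhood of $S$. As $S$ is smooth and affine, we may then assume that there is an equivariant retraction $\pi:V_{S_0}\to V_S$. Write
$$W=\pi^*(W|_{V_S})+\sum_jz_jg_j.$$
Then $\iota_*K$ is the tensor product of $\pi^*K$ with the Koszul factorization of $\sum z_jg_j$. Hence, up to shift, $\iota^*\iota_*K$ is the iterated cone of the operators $g_j$ on $K$.

The differential $dW$ vanishes at points over $\Sigma$. Evaluating it on the kernel of $d\pi$, we see that the $g_j$ vanish at those points. So the $g_j$ act nilpotently on each object of $\MF_\Lambda(V_S)$. An object lies in the thick subcategory generated by the cone of any of its nilpotent operators. Applying this $d$ times finishes the proof. \qed

\bigskip

\centerline{\bf Part II: Global theory.}

\section{A homologically contractible tower of charts} \label{s:tower}

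\ssec{Statement of the result}

Let $X$ be a stack, and let $U$ be a classical algebraic space of finite type over $X$. For a chart $Y$, let $f:U_Y\to U$ be its base change, and put
$$K_Y:=\Cone(f_!f^!\BC_U\to\BC_U).$$
This constructible complex is covariant in $Y$. Up to shift, its stalks are the reduced homology of the fibers of $f$.

\begin{prop} \label{p:tower}
There is a sequence of charts $Y_1\to Y_2\to\cdots$ such that:

\emph{(T1)} each map $K_{Y_n}\to K_{Y_{n+1}}$ is zero;

\emph{(T2)} each point of $U$ lifts to $U_{Y_1}$ with the same residue field.
\end{prop}

Charts of $X^\cl$, and maps between them, extend to $X$. Indeed, the obstructions along the Postnikov tower lie in the higher cohomology of quasi-coherent sheaves on affine schemes. So we assume in this section that $X$ is classical.

\ssec{Factoring a map through a chart}

\begin{lem} \label{l:factor}
Any map $T\to X$ from an affine scheme of finite type factors through a chart.
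\end{lem}

\sssec{}

Define an \emph{envelope} of $T$ to be a Noetherian affine formal $X$-scheme $\CY$ with $T$ as a subscheme of definition, subject to the following condition. \'Etale locally on $T$, it is the completion of a chart along a closed embedding of $T$.

An envelope is formally smooth over $X$, because local lifts to an affine square-zero extension form a torsor under a quasi-coherent sheaf. The sheaf $\Omega_{\CY/X}$ is a vector bundle. We can make it free by replacing $\CY$ with the completed total space of a suitable vector bundle. Envelopes restrict to affine \'etale $T$-schemes.

Let $\CY_1$ and $\CY_2$ be envelopes whose cotangent bundles are free of ranks $r_1$ and $r_2$. Then
\begin{equation} \label{e:stable}
\CY_1\times\widehat\BA{}^{r_2}\simeq\CY_2\times\widehat\BA{}^{r_1}
\end{equation}
as envelopes. Indeed, let $\CY_{12}$ be the completion of $\CY_1\times_X\CY_2$ along $T$. By formal smoothness, $\CY_{12}\to\CY_1$ has a section extending the given one on $T$. Its conormal bundle is free of rank $r_2$. A lift of a basis identifies $\CY_{12}$ with the left-hand side of \eqref{e:stable}. The right-hand side is symmetric.

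\sssec{}

We claim that $T$ has an envelope. By \cite[Th\'eor\`eme~6.3]{LM}, any field-valued point of $X$ lifts to a chart. By smoothness, $T\to X$ lifts to charts Nisnevich locally. Multiplying a chart by an affine space makes the lift a closed embedding. So envelopes exist Nisnevich locally.

The Nisnevich topology on affine \'etale $T$-schemes is generated by distinguished squares of affine schemes \cite[Proposition~2.3.2]{AHW}. It therefore suffices to treat such a square, with $T_1\subset T$ open and $T_2\to T$ \'etale, in which $T_1$ and $T_2$ have envelopes.

By \eqref{e:stable}, after stabilization the two envelopes become isomorphic over $T_1\times_TT_2$. For a distinguished square no cocycle condition arises. So the infinitesimal neighborhoods glue, together with their maps to $X$, to an adic system of nilpotent thickenings of $T$. These are affine, and they form an envelope $\on{Spf}R$.

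\sssec{Proof of Lemma~\ref{l:factor}}

Since $X$ has affine stabilizers and $T$ is excellent, the map $\on{Spf}R\to X$ comes from a map $\Spec R\to X$, by Tannaka duality \cite[Corollary~1.5]{HR}. This map is formally versal at $T$.

Now apply Artin algebraization for pairs \cite[Theorems~1.1 and 2.3]{AHHR}. It gives an affine $X$-scheme $Y$ of finite type that contains $T$, has completion $\on{Spf}R$ along $T$, and is smooth over $X$ near $T$. An affine open neighborhood of $T$ in the smooth locus is the required chart. \qed

\ssec{Proof of Proposition~\ref{p:tower}}

\sssec{Step 1}

Let $Y$ be a surjective chart, and put $Q:=Y\times_XY$. Suppose that we have an affine scheme $Q'\to Q$ of finite type such that $H_*(Q'_x)\to H_*(Q_x)$ is surjective for all $x\in X(\BC)$. We construct a map of charts $Y\to Y'$ that is zero on the reduced homology of all fibers.

Choose a closed embedding of $Q'\times\{0,1\}$ into some $\BA^n$. Together with the two projections $Q'\to Y$, it gives a closed embedding $Q'\times\{0,1\}\to Y\times\BA^n$. Put
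$$T:=(Y\times\BA^n)\underset{Q'\times\{0,1\}}\sqcup(Q'\times\BA^1).$$
This is an affine scheme of finite type. It is also a pushout in stacks \cite[Theorem~1.8]{AHHR}, so it maps to $X$. By Lemma~\ref{l:factor}, this map factors through a chart $Y'$. Map $Y$ to $Y'$ via $Y\times0$.

By construction, the two maps $Q'_x\to Y_x\to Y'_x$ are homotopic. So the two maps $Y_x\times Y_x=Q_x\to Y'_x$ agree on homology. Restricting to $Y_x\times\{y\}$, we see that $Y_x\to Y'_x$ acts on homology as a constant map.

\sssec{Step 2}

Suppose that $Q'$ exists for every surjective chart. By \cite[Th\'eor\`eme~6.3]{LM} and Noetherian induction on $U$, there is a surjective chart $Y_1$ satisfying (T2). Step 1 extends it to a tower in which all the maps $K_{Y_m}\to K_{Y_{m+1}}$ vanish on cohomology sheaves.

Such a map sends $\tau^{\leq q}K_{Y_m}$ through $\tau^{\leq q-1}K_{Y_{m+1}}$. Fix $n$. There is $c$ such that $\Ext^p(K_{Y_n},\CF)=0$ for all $p>c$ and all constructible sheaves $\CF$ on $U$. For large $m$, the map $K_{Y_n}\to K_{Y_m}$ factors through $\tau^{<-c}K_{Y_m}$, and so it is zero. Passing to a subsequence that begins with $Y_1$, we obtain (T1).

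\sssec{Step 3}

If $X$ has affine diagonal, then $Q$ is affine and we take $Q'=Q$. So the proposition holds for such $X$.

In general, $Q$ is a separated algebraic space, so the proposition holds with both $X$ and $U$ replaced by $Q$. Let $f:Q'\to Q$ be the second chart of the resulting tower. By (T1), the map $\BC_Q\to K_{Q'}$ is zero, so $f_!f^!\BC_Q\to\BC_Q$ has a section. This persists after base change to $Q_x$. Hence $H_*(Q'_x)\to H_*(Q_x)$ is surjective, as required. \qed

\section{Proof of Theorem~\ref{t:main}} \label{s:proof}

\ssec{What remains to be shown?}

\sssec{}

Let $X$ and $U$ be as in Theorem~\ref{t:main}, and fix a tower as in Proposition~\ref{p:tower}. For $Y$ equal to $X$ or to a chart, consider the $\BZ/2$-graded vector spaces
$$\sE_\Lambda(Y):=\HP_*(\DT_\Lambda(Y)),\qquad\sT_\Lambda(Y):=\bigoplus_jH^{*+2j}_\Lambda(U_Y,\Phi).$$

Let $\sF$ be one of the theories $\sE$ and $\sT$. Let $\sF_\Lambda(X,Y_n)$ be the cohomology of the fiber of the pullback map from $X$ to $Y_n$. We say that $\sF_\Lambda$ is \emph{$r$-stable} if all the maps $\sF_\Lambda(X,Y_{n+r})\to\sF_\Lambda(X,Y_n)$ are zero. The long exact sequences then give:
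\begin{itemize}
\item[(i)] $\sF_\Lambda(X)\to\sF_\Lambda(Y_n)$ is injective for $n>r$;
\item[(ii)] $\sF_\Lambda(X)$ and $\sF_\Lambda(Y_{n+r})$ have the same image in $\sF_\Lambda(Y_n)$, for all $n$.
\end{itemize}
For (i), note that $\sF_\Lambda(X,Y_n)\to\sF_\Lambda(X)$ factors through $\sF_\Lambda(X,Y_{n-r})$. Conversely, if the map in (i) is injective for all $n$, and (ii) holds with $r=1$, then $\sF_\Lambda$ is $1$-stable.

\sssec{}

\emph{The theory $\sT_\Lambda$ is $1$-stable for every $\Lambda$.} Indeed, since $f:U_Y\to U$ is smooth, we have
$$\RG_\Lambda(U_Y,f^*\Phi)\simeq\RHom(f_!f^!\BC_U,\RG_\Lambda\Phi).$$
So $\sT_\Lambda(X,Y)$ is computed by $\RHom(K_Y,\RG_\Lambda\Phi)$, and the claim follows from (T1).

\sssec{} \label{sss:compare}

Fix $m$. By Lemma~\ref{l:pres}, we can choose a presentation of $Y_m$ and induce from it presentations of $Y_{m-1},\dots,Y_1$ in turn. This gives transversal maps of models $V_1\to\dots\to V_m$.

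Identify the pullback of $\Phi$ with an even shift of $\phi_W$ on $V_m$, as in Sect.~\ref{sss:pres}. By Lemma~\ref{l:transv}, this induces such an identification on each $V_n$. Now (M1) and Theorem~\ref{t:local} give isomorphisms
\begin{equation} \label{e:charts}
\sE_\Lambda(Y_n)\simeq\sT_\Lambda(Y_n),\qquad n\leq m.
\end{equation}
They commute with pullback along the tower and with the long exact sequences in $\Lambda$.

\sssec{}

We will prove:

\begin{prop} \label{p:descent}
There is $r\geq1$ such that $\sE_\Lambda$ satisfies \emph{(i)} and \emph{(ii)} for all conical locally closed $\Lambda\subset U$.
\end{prop}

This implies Theorem~\ref{t:main}. Indeed, take $n=r+1$ and $m=2r+1$. Then \eqref{e:charts} gives
$$\sE_\Lambda(X)\simeq\on{Im}\bigl(\sE_\Lambda(Y_m)\to\sE_\Lambda(Y_n)\bigr)\simeq\on{Im}\bigl(\sT_\Lambda(Y_m)\to\sT_\Lambda(Y_n)\bigr)\simeq\sT_\Lambda(X).$$
These isomorphisms are restrictions of \eqref{e:charts} for one fixed $n$. Hence they commute with the long exact sequences.

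\ssec{Proof of Proposition~\ref{p:descent}, Step 1}

Assume first that $P=U/\BG_m$ is an algebraic space.

\sssec{}

Let $\Lambda$ be locally closed in a subset that is split by $Y_1$. We claim that $\sE_\Lambda$ is $1$-stable.

Given $n$, apply Sect.~\ref{sss:compare} with $m=n+1$. Choose a slice $V_S\subset V_1$ for the resulting presentation of $Y_1$. Write $\sE_\Lambda(S)$ and $\sT_\Lambda(S)$ for the two sides of Theorem~\ref{t:local} for $V_S$. We obtain a commutative diagram
$$
\begin{CD}
\sE_\Lambda(X) @>>> \sE_\Lambda(Y_{n+1}) @>>> \sE_\Lambda(Y_n) @>>> \sE_\Lambda(S)\\
@. @V{\sim}VV @V{\sim}VV @V{\sim}VV\\
\sT_\Lambda(X) @>>> \sT_\Lambda(Y_{n+1}) @>>> \sT_\Lambda(Y_n) @>>> \sT_\Lambda(S).
\end{CD}
$$
The composite of the top row is an isomorphism by Theorem~\ref{t:slice}. The composite of the bottom row is an isomorphism by Lemma~\ref{l:transv} and excision for the \'etale neighborhood $\Sigma$.

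In particular, $\sE_\Lambda(X)\to\sE_\Lambda(Y_n)$ is injective. Since $\sT_\Lambda$ is $1$-stable, the image of $\sT_\Lambda(Y_{n+1})$ in $\sT_\Lambda(Y_n)$ equals that of $\sT_\Lambda(X)$. It therefore injects into $\sT_\Lambda(S)$.

By the diagram, the image $I$ of $\sE_\Lambda(Y_{n+1})$ in $\sE_\Lambda(Y_n)$ injects into $\sE_\Lambda(S)$. But $I$ contains the image of $\sE_\Lambda(X)$, which already surjects onto $\sE_\Lambda(S)$. So $I$ equals the image of $\sE_\Lambda(X)$. This proves the claim.

\sssec{}

Points of $P$ lift to $U$ with the same residue field. So by (T2), Lemma~\ref{l:strata} applies to $Y_1$. Let $r$ be the number of strata.

Let $\Lambda$ be arbitrary. The complex computing $\sE_\Lambda(X,Y_n)$ has a filtration of length $r$, functorial in $n$. Its graded pieces are the corresponding complexes for the subsets $\Lambda\cap(P_i-P_{i-1})$. By the claim, each transition map vanishes on the cohomology of the graded pieces. So a composite of $r$ transition maps vanishes on cohomology. Thus $\sE_\Lambda$ is $r$-stable.

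\ssec{Proof of Proposition~\ref{p:descent}, Step 2} \label{ss:plus}

\sssec{}

In general, put $\Omega:=0\times_{\BA^1}0$ and $X^+:=X\times\Omega$. Then $\Sing(X^+)=\Sing(X)\times\BA^1$. Put $U^+:=U\times(\BA^1-0)$ and $\Lambda^+:=\Lambda\times(\BA^1-0)$.

The quotient $U^+/\BG_m\simeq U$ is an algebraic space. The tower $Y_n^+:=Y_n\times\Omega$ satisfies (T1) and (T2) for $U^+$. So Step 1 gives (i) and (ii) for $\sE_{\Lambda^+}$, with $r$ independent of $\Lambda$.

Singular support is compatible with external products (\cite[Sect.~4.6]{AG1} and smooth descent), and $\Coh(\Omega)=\Perf(\BC[t])$. Hence
\begin{equation} \label{e:plus}
\DT_{\Lambda^+}(Y^+)\simeq\DT_\Lambda(Y)\otimes\bD_1,
\end{equation}
functorially in $Y$, which is $X$ or a chart. By Lemma~\ref{l:period}, we get functorial exact sequences
$$0\to\sE_\Lambda(Y)\to\sE_{\Lambda^+}(Y^+)\overset\partial\longrightarrow\sE_\Lambda(Y)[1]\to0.$$

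\sssec{}

Property (i) for $\sE_\Lambda$ follows at once. It suffices to check (ii) for $n>r$, at the cost of replacing $r$ by $2r$.

Let $\alpha\in\sE_\Lambda(Y_{n+r})$. Its image in $\sE_{\Lambda^+}(Y_n^+)$ comes from some $\beta\in\sE_{\Lambda^+}(X^+)$. Then $\partial\beta$ restricts to zero on $Y_n$, so $\partial\beta=0$ by (i). Thus $\beta\in\sE_\Lambda(X)$, and it has the same restriction to $Y_n$ as $\alpha$.

This proves Proposition~\ref{p:descent}, and with it Theorem~\ref{t:main}. \qed

\ssec{Complements} \label{ss:complements}

We keep the hypotheses of Theorem~\ref{t:main}, and put $\bC:=\DT_\Lambda(X)$.

\begin{prop} \label{p:vanish}
Let $\sF$ be a localizing invariant. Assume that it vanishes on $\Coh(H)/\Perf(H)$ whenever $H$ is the derived zero locus of a function on a smooth affine scheme. Then $\sF(\bC)=0$.
\end{prop}

\begin{proof}
By Zariski descent and localization, $\sF$ vanishes on $\MF_\Lambda(V)$ for all free models. By Lemma~\ref{l:strata}, Theorem~\ref{t:slice} and \eqref{e:plus}, it vanishes on $\bC\otimes\bD_1$. So the first map in
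$$\sF(\bC\otimes\MF_0(\BA^1))\to\sF(\bC\otimes\MF(\BA^1))\to\sF(\bC)$$
is an isomorphism. The second map, restriction to $0$, is a split surjection. The composite is induced by $M\mapsto\Cone(t:M[-2]\to M)$ on finite-dimensional modules, so it is zero by additivity.
\end{proof}

\begin{cor}
The Chern character $K^{\mathrm{top}}(\bC)\otimes\BC\to\HP(\bC)$ of \cite{Bl} is an isomorphism.
\end{cor}

\begin{proof}
Its cone vanishes on $\Perf(H)$ and $\Coh(H)$ by \cite[Theorems~A and B]{Kh2}.
\end{proof}

\sssec{}

In \cite{Ef} and \cite{Sc2}, periodic cyclic homology is formed from the $\BZ/2$-graded Hochschild complex. For a $\BZ$-graded category this amounts to
$$\HP'(-):=\bigl(\on{HH}(-)\otimes\BC[\beta^{\pm1}]\bigr)^{tS^1},\qquad\deg\beta=2.$$
It is a module over the graded field $R:=\BC[\beta^{\pm1}]^{tS^1}=\BC(\!(u/\beta)\!)[\beta^{\pm1}]$.

\begin{cor}
The natural map $\HP_*(\bC)\otimes_{\BC[u^{\pm1}]}R\to\HP'_*(\bC)$ is an isomorphism. Hence Conjecture~\ref{c:Toda} also holds for $\HP'$, with scalars extended to $R$.
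\end{cor}

\begin{proof}
The map is injective for every category. Indeed, take an $R$-linear relation among basis elements of $\HP_*$. The projections of $\BC[\beta^{\pm1}]$ onto the powers of $\beta$ turn it into relations over $\BC[u^{\pm1}]$, so all of its coefficients vanish.

For $\Coh(H)/\Perf(H)$, the two sides have the same finite dimension over $R$, by Theorem~\ref{t:local} and \cite[Main Theorem~2]{Sc2}. Now apply Proposition~\ref{p:vanish} to the cone of the map.
\end{proof}

\end{document}
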